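\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\diag}{diag}
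\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global solutions of the tt* equations]{The global solutions of the massive tt* equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The global solutions of the tt* equations of Cecotti and Vafa have been classified when the equations are of Toda type. We classify them for any number of massive vacua and any distinct critical values, with no cyclic symmetry. Their asymptotic data form an explicit compact star-shaped set. Their Stokes matrices are exactly those whose reflection group is the monodromy of a polarized variation of Hodge structure with vanishing cycles of type $(0,0)$. We deduce the converse of a theorem of Hertling and Sabbah, and we show that for three vacua the connection problem for $\hat c>1$ is the uniformization problem.
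\end{abstract}

\maketitle

\section{The equations}\label{1}

Let $u_1,\dots,u_n$ be distinct complex numbers, $n\ge2$, and let $U=\diag(u_1,\dots,u_n)$. The tt* equations of a massive theory with these critical values, along its renormalization group flow, are
\begin{equation}\label{tt}
(G^{-1}G_t)_{\bar t}=[\,U,\,G^{-1}\bar UG\,],\qquad G=G(|t|)\in\cM.
\end{equation}
Here $\cM$ is the space of positive definite Hermitian matrices with $G^TG=I$. Thus $\cM=\exp\fp$, where $\fp$ is the space of Hermitian skew-symmetric matrices. A solution is \emph{global} if it is smooth on $\C^\ast$. Rotating the $u_k$ does not change (\ref{tt}), so we always assume
\begin{equation}\label{order}
\re u_1<\dots<\re u_n .
\end{equation}

The equations are due to Cecotti and Vafa \cite{CV91}. By \cite{Du93},\cite{CV93}, each real upper triangular matrix $S$ with unit diagonal is the Stokes matrix of a solution near $t=\infty$. In general this solution acquires poles as $|t|$ decreases, whereas the solution attached to a field theory has none. The classification programme of \cite{CV93} therefore rests on the question: \emph{which $S$ give global solutions?} The necessary condition used there is that the eigenvalues of $S^TS^{-1}$ have modulus $1$.

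A complete answer is known for $n=2$ \cite{MTW77}, and for the cyclically symmetric solutions when the $u_k$ are the $n$-th roots of unity. The latter are the solutions of the tt*-Toda equations, treated by Guest, Its and Lin \cite{GL14},\cite{GIL2},\cite{GIL} and by Mochizuki \cite{Mo14}. The recent article \cite{Gu26} describes the Toda case as the limit of present knowledge. Outside it there are criteria for smoothness near one end \cite{HSe07},\cite{Mo11}, and there are sufficient conditions for global smoothness. Sabbah \cite{Sa08} obtained global solutions as Fourier--Laplace transforms of variations of Hodge structure, and from this Hertling and Sabbah \cite{HSa11} deduced that $S+S^T\ge0$ is sufficient.

In this article we answer the question for all $n$ and all $u=(u_1,\dots,u_n)$. Let $\cS(u)$ be the set of Stokes matrices of global solutions, normalized as in section \ref{2}. We write $r=|t|$.

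\medskip
{\em (I) The asymptotic data at $t=0$.} For $m\in\fp$ let $E_\mu$ be the $\mu$-eigenspace of $m$, and put
\[
\cA(u)=\Big\{m\in\fp \ \Big|\ UE_\mu\subseteq \bigoplus_{\mu'\ge\mu-1}E_{\mu'}\ \text{ for all }\mu\Big\}.
\]

\begin{theorem}\label{A}
For each $m\in\cA(u)$ there is exactly one global solution $G$ such that
\begin{equation}\label{asym}
\|\,r^{-m}\,G\,r^{-m}\|=r^{o(1)},\qquad r\to0,
\end{equation}
and every global solution arises from exactly one $m\in\cA(u)$. The set $\cA(u)$ is compact and star-shaped, and the map $m\mapsto S$ is a homeomorphism $\cA(u)\to\cS(u)$.
\end{theorem}

Hence $\cS(u)$ is compact and contractible, and contains only finitely many integer matrices. The eigenvalues $\mu_1,\dots,\mu_n$ of $m$ are the charges of the conformal limit, and $\hat c=2\max\mu_j$ is its central charge.

\medskip
{\em (II) The Stokes data.} Let $S$ be real and upper triangular with unit diagonal. Choose a rational number $\ka\in(0,1)$ such that the Hermitian matrix
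\[
H=\frac{qS-S^T}{q-1},\qquad q=e^{2\pi i\ka},
\]
is invertible. This excludes finitely many $\ka$. Write $\lan v,v'\ran=v'^\dagger Hv$. Let $X=\C\setminus\{u_1,\dots,u_n\}$, and let $X_+$ be the complement of the vertical rays going down from the $u_k$. Let $\V$ be the flat bundle on $X$ which has a flat frame $\de_1,\dots,\de_n$ on $X_+$, identified with the standard basis of $\C^n$, and whose monodromy around $u_k$ is the complex reflection
\begin{equation}\label{Tk}
T_kv=v+(q-1)\lan v,\de_k\ran\,\de_k .
\end{equation}
The form $\lan\ ,\ \ran$ is flat. For $\ka=\frac12$ the $T_k$ generate the real reflection group of $S+S^T$.

A \emph{polarized variation of Hodge structure} on $\V$ is a smooth orthogonal decomposition $\V=\bigoplus_{p\in\Z}\cH^p$ such that $(-1)^p\lan\ ,\ \ran$ is positive definite on $\cH^p$, and such that the flat derivatives satisfy
\begin{equation}\label{trans}
\pa_w\cH^p\subseteq\cH^p\oplus\cH^{p-1},\qquad
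\pa_{\bar w}\cH^p\subseteq\cH^p\oplus\cH^{p+1}.
\end{equation}
With $\pi^p$ the projection to $\cH^p$, the Hodge norm is $|v|^2=\sum(-1)^p\lan\pi^pv,\pi^pv\ran$. We say that the variation is \emph{of Lefschetz type} if, for all $k$ and all $p\ne0$, we have $|\pi^p\de_k|\to0$ as $w\to u_k$ vertically from above.

\begin{theorem}\label{B}
$S\in\cS(u)$ if and only if $\V$ carries a polarized variation of Hodge structure of Lefschetz type. This variation is unique, and
\begin{equation}\label{hp}
\rank\cH^p=h^p:=\#\{\,j\mid p-\ka<\mu_j<p+1-\ka\,\}.
\end{equation}
\end{theorem}

Thus every global solution has the Hodge theory of a Landau--Ginzburg model, with the $\de_k$ as vanishing cycles. As $\ka$ varies, (\ref{hp}) determines the charges, including their integer parts.

\medskip
{\em (III) The threshold $\hat c=1$.} The dependence of the criterion on $u$ changes at $\hat c=1$.

\begin{theorem}\label{C}
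(a) $S$ is the Stokes matrix of a global solution with $\hat c<1$ (respectively $\hat c\le1$) if and only if $S+S^T>0$ (respectively $S+S^T\ge0$).

(b) The interior of $\cS(u)$ is $\{S\mid S+S^T>0\}$.

(c) If $S\in\cS(u)$ for all $u$ in some non-empty open set, then $S+S^T\ge0$.
\end{theorem}

Part (c) is the converse of the theorem of Hertling and Sabbah. For integer $S$, part (a) says that $\hat c<1$ holds exactly when $S+S^T$ is the Gram matrix of a basis of roots of a sum of ADE root lattices, as predicted in \cite{CV93}. In the Toda case the signature of $S+S^T$ was computed in \cite{Ho17}.

For $n=3$ we can describe all the remaining solutions. For $1<c\le2$ there is a unique conformal metric of curvature $-1$ on $X$ with cone angle $\pi$ at each $u_k$ and cone angle $(2-c)\pi$ at $\infty$, where angle $0$ means a cusp \cite{He62}. Its developing map on $X_+$ sends $u_1,u_2,u_3$ to points $p_1,p_2,p_3$ of the hyperbolic plane.

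\begin{theorem}\label{D}
Let $n=3$. Then $\hat c\le2$. For each $c\in(1,2]$ there are exactly four global solutions with $\hat c=c$, and their Stokes matrices are given by
\[
S_{jk}=2\,\eps_j\eps_k\cosh\dist(p_j,p_k)\quad (j<k),\qquad \eps_j=\pm1.
\]
\end{theorem}

So the eigenvalue condition of \cite{CV93} is not sufficient, even for integer matrices. For example, the Stokes matrices of $\C P^2$ can give a global solution only when $u_1,u_2,u_3$ form an equilateral triangle (Corollary \ref{markov}). We do not attempt to list the integer points of $\cS(u)$ for $n\ge4$.

Let us indicate the origin of the methods. Theorem \ref{A} is a statement of Kobayashi--Hitchin type, in the spirit of \cite{BB04} and of its use in \cite{Mo14}. We prove it directly, by convexity, in an appendix (section \ref{7}). The implication ``if'' in Theorem \ref{B} is in substance the theorem of Sabbah \cite{Sa08}. In section \ref{5} we give a short new proof, as a vanishing lemma which, unlike those of \cite{GIL2},\cite{GIL}, needs no positivity of $S+S^T$. The main point is the implication ``only if'', proved in section \ref{4}. This is a Nahm transform (cf.\ \cite{Sz07},\cite{CGV14}), in which the Hodge grading appears as angular momentum. The radial condition reduces its analysis to ordinary differential equations. Theorems \ref{C} and \ref{D} are proved in section \ref{6}.

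\section{Isomonodromy formulation}\label{2}

In this section we recall the linear system of \cite{Du93},\cite{CV93}, and show that all global solutions come from one Riemann--Hilbert problem.

\subsection{The linear system}\label{2.1} \

Write $t=re^{i\phi}$ and $s=\log r$. Let $h(a,b)=b^\dagger Ga$. We denote the corresponding norms of vectors and matrices by $|\cdot|_G$, and the adjoint by $A^\ast=G^{-1}A^\dagger G$. Put
\[
Q=\tfrac12G^{-1}G_s,\qquad \nabla=\pa_s+Q.
\]
Then $\nabla$ preserves $h$, we have $Q^\ast=Q=-Q^T$, and $U^\ast$ is symmetric. Equation (\ref{tt}) reads $Q_s=2r^2[U,U^\ast]$. The following facts are proved in section \ref{7}, together with the bijection $G\leftrightarrow m$. That section is independent of the others.

\begin{proposition}\label{ends}
Let $G$ be a global solution, with asymptotic data $m$.

(a) As $r\to\infty$, both $G-I$ and $Q$ are $O(e^{-cr})$ for some $c>0$.

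(b) As $r\to0$, we have $r|U|_G\to0$. In a $\nabla$-parallel unitary frame, $Q$ converges to a matrix with eigenvalues $\mu_1,\dots,\mu_n$.
\end{proposition}

Equation (\ref{tt}) is the compatibility condition of
\begin{equation}\label{lin}
x\pa_x\Psi=-\Big(xU+Q-\frac{r^2}{x}U^\ast\Big)\Psi,\qquad
r\pa_r\Psi=-\frac{2r^2}{x}U^\ast\Psi .
\end{equation}
Let $\cE(x)=\exp(-xU-r^2\bar U/x)$. The diagonal of $Q$ is zero, and by (\ref{order}) no Stokes ray is real. So there are unique solutions $\Psi_\pm=Y_\pm\cE$ of the first equation on $\pm\im x\ge0$ with $Y_\pm\to I$ as $x\to\infty$, and they satisfy the second equation as well (\cite{FIKN06}, chapters 1 and 4). If $\Psi(x)$ is a solution then so is $\Psi(-x)^{-T}$, whence
\begin{equation}\label{anti}
\Psi_-(x)=\Psi_+(-x)^{-T}.
\end{equation}
It follows that there is a constant upper triangular matrix $S$ with unit diagonal such that
\begin{equation}\label{stokes}
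\Psi_-=\Psi_+S^T\ \ (x>0),\qquad \Psi_-=\Psi_+S\ \ (x<0).
\end{equation}
This is the \emph{Stokes matrix} of $G$.

\subsection{The connection matrix}\label{2.2} \

\begin{lemma}\label{conn}
For a global solution, $\overline{\Psi_\pm(r^2/\bar x)}=G\,\Psi_\pm(x)$. In particular $S$ is real, and $Y_\pm\to G^{-1}$ as $x\to0$.
\end{lemma}

\begin{proof}
Using $\bar G=G^{-1}$ one checks that $G^{-1}\overline{\Psi_+(r^2/\bar x)}$ solves both equations (\ref{lin}). So it equals $\Psi_+C$ with $C$ constant. By (\ref{anti}) it suffices to prove $C=I$.

Fix $k$. Let $y(x,r)\in\Lambda^k\C^n$ be the exterior product of the last $k$ columns of $Y_+$, let $y_\infty=e_{n-k+1}\wedge\dots\wedge e_n$, and let $\la=u_{n-k+1}+\dots+u_n$. With matrices acting on $\Lambda^k\C^n$ as derivations,
\[
x\pa_xy=\Big(x(\la-U)-\frac{r^2}{x}(\bar\la-\bar U)\Big)y-Qy+\frac{r^2}{x}(U^\ast-\bar U)y .
\]
Take $x\ge r\ge1$ real. Put $\eps=\|Q\|+r\|U^\ast-\bar U\|$ and $M=\sup_{x\ge r}\|y\|$, and integrate from $x=\infty$. On each standard basis vector other than $y_\infty$, the eigenvalue of $\la-U$ has positive real part. For $x'\ge x$ we have $x'+r^2/x'-x-r^2/x\ge(x'-x)^2/x'$. So these components of $y$ are bounded by a constant times
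\[
\eps M\int_x^\infty e^{-c(x'-x)^2/x'}\,\frac{dx'}{x'}=O(\eps Mx^{-1/2}).
\]
As $Q$ has zero diagonal, the $y_\infty$-component is then $1+O(\eps M)$. By Proposition \ref{ends}(a), $\eps\to0$, so $y(r,r)\to y_\infty$ as $r\to\infty$.

Now restrict to $x=r$, where (\ref{lin}) gives $d\Psi/dr=-(U+U^\ast+Q/r)\Psi$. The coefficient is $-2\re U$ plus an integrable term. By Gronwall's inequality, no nonzero solution in $\Lambda^k\C^n$ is $o(e^{-2r\re\la})$. The products of the last $k$ columns of $\Psi_+$ and of $G^{-1}\bar\Psi_+$ are both $(y_\infty+o(1))e^{-2r\re\la}$, so they are equal. This holds for all $k$, so $C$ is lower triangular with unit diagonal. The same argument for $x\le-r$ and the first $k$ columns shows that $C$ is upper triangular.
\end{proof}

\subsection{The Riemann--Hilbert problem}\label{2.3} \

Given $u$, a real $S$, and $r>0$, let $J=\cE S^T\cE^{-1}$ for $x>0$ and $J=\cE S\cE^{-1}$ for $x<0$. By (\ref{order}), $J$ is smooth on $\R\cup\{\infty\}$ and $J-I$ vanishes to infinite order at $0$ and $\infty$. The problem $\mathrm{RH}(u,S,r)$ is to find $Y_\pm$, holomorphic on $\pm\im x>0$ and continuous on the closures in the Riemann sphere, with
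\[
Y_-=Y_+J\ \text{ on }\R,\qquad Y_\pm(\infty)=I.
\]
Rescaling $x$ identifies it with $\mathrm{RH}(ru,S,1)$.

We use the following standard facts (\cite{FIKN06}, chapters 3 and 8; \cite{PS86}, chapter 8). A solution is unique, has determinant $1$, and is smooth up to the boundary and in the parameters. It exists for large $r$, and then
\begin{equation}\label{small}
Y_\pm=I+O(e^{-cr})\quad\text{uniformly in }x.
\end{equation}
Finally, since $\det J=1$, the indices in the Birkhoff factorization of $J$ add up to zero. So if there is no solution, there is a nonzero pair of holomorphic row vectors, smooth up to the boundary, with
\begin{equation}\label{hom}
\rho_-=\rho_+J,\qquad \|\rho_\pm(x)\|\le C(1+|x|)^{-1}.
\end{equation}

\begin{proposition}\label{RH}
$S\in\cS(u)$ if and only if $S$ is real and $\mathrm{RH}(u,S,r)$ is solvable for all $r>0$. The global solution with Stokes matrix $S$ is then unique, and is $G=Y_\pm(0)^{-1}$.
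\end{proposition}

\begin{proof}
Necessity and the formula for $G$ follow from Lemma \ref{conn}. Conversely, put $G=Y(0)^{-1}$. Uniqueness gives $Y(-x)^{-T}=Y(x)$ and $\overline{Y(r^2/\bar x)}=\overline{Y(0)}\,Y(x)$. So $G$ is orthogonal and Hermitian. It is positive by (\ref{small}) and continuity. For $\Psi=Y\cE$, Liouville's theorem gives
\[
r\pa_r\Psi=-2r^2x^{-1}U^\ast\Psi,\qquad (x\pa_x+\tfrac12r\pa_r)\Psi=-(xU+Q)\Psi .
\]
This is (\ref{lin}), so $G$ solves (\ref{tt}) and has Stokes matrix $S$.
\end{proof}

From now on we write $\Psi_\pm(t)$ for the value at $x=t$, $r=|t|$. For a global solution, (\ref{lin}) and Lemma \ref{conn} give
\begin{equation}\label{tplane}
d\Psi_\pm=-\Big(Q\frac{dt}t+U\,dt+U^\ast d\bar t\Big)\Psi_\pm,\qquad \bar\Psi_\pm=G\Psi_\pm .
\end{equation}

\begin{lemma}\label{eig}
If $S\in\cS(u)$, the eigenvalues of $S^TS^{-1}$ are the $e^{-2\pi i\mu_j}$. Hence $H$ is invertible if and only if $\ka+\mu_j\notin\Z$ for all $j$.
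\end{lemma}

\begin{proof}
By (\ref{stokes}), $S^TS^{-1}$ is the monodromy of $\pa_\phi\Psi=-i(Q+tU-\bar tU^\ast)\Psi$ on any circle. Let $r\to0$ and use Proposition \ref{ends}(b).
\end{proof}

\section{Definition of periods}\label{3}

The relation between Stokes matrices and reflections is classical \cite{BJL81}. In this section we put it in the form that we need. For $w\in X$ write
\[
B=U-w,\qquad B_j=u_j-w .
\]

Let $X_-$ be the complement of the vertical rays going up from the $u_k$. Then $X=X_+\cup X_-$, and $X_+\cap X_-$ consists of $n+1$ vertical strips, which we number $0,\dots,n$ from the left. Let $A_k$ be the invertible matrix whose first $k$ rows are those of $\bar qS^T$ and whose other rows are those of $S$. Glue the trivial flat bundles on $X_\pm$, with fibre coordinates $z^\pm\in\C^n$, by
\begin{equation}\label{glue}
z^-=A_kz^+\quad\text{on strip }k.
\end{equation}
We have $A_{k-1}-A_k=e_ke_k^T(S-\bar qS^T)$ and $A_ke_k=\bar qe_k$. So the monodromy around $u_k$ is
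\[
A_k^{-1}A_{k-1}=I+e_ke_k^T(qS-S^T)=T_k ,
\]
and the glued bundle is $\V$.

Observe that $w\in X_\pm$ exactly when, for each $j$, the sector $0\le\pm\arg x\le\pi$ contains a ray on which $\re(B_jx)>0$.

\begin{lemma}\label{per}
Let $\omega_\pm$ be row vectors of $1$-forms on these two sectors, with
\[
\omega_-|_{\arg x=0}=\omega_+|_{\arg x=0}\,S^T,\qquad
\omega_-|_{\arg x=-\pi}=\bar q\,\omega_+|_{\arg x=\pi}\,S .
\]
Suppose that the integral $z_j^\pm$ of the $j$-th entry of $\omega_\pm$, along a ray on which $\re(B_jx)>0$, converges and does not depend on the ray. Then the $z^\pm$ define a vector of $\V_w$.
\end{lemma}

\begin{proof}
On strip $k$ use the positive axis for $j>k$ and the negative axis for $j\le k$. This gives $z_j^-=\sum_{l\ge j}S_{jl}z_l^+$ for $j>k$ and $z_j^-=\bar q\sum_{l\le j}S_{lj}z^+_l$ for $j\le k$, which is (\ref{glue}).
\end{proof}

\section{Construction of the Hodge bundles}\label{4}

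In this section $G$ is a global solution. We shall construct a variation of Lefschetz type which satisfies (\ref{hp}).

\subsection{Closed forms}\label{4.1} \

For $w\in X$ put $\Psi^w_\pm=e^{wt+\bar w\bar t}\,\Psi_\pm(t)$ and
\[
D=d+Q\frac{dt}{t}-B\,dt-B^\ast d\bar t .
\]
By (\ref{tplane}), $d\big((\Psi^w_\pm)^T\xi\big)=(\Psi_\pm^w)^TD\xi$ for any $\C^n$-valued form $\xi$. The matrices $\Psi_\pm^w$ still satisfy (\ref{anti}), (\ref{stokes}) and $\bar\Psi^w_\pm=G\Psi^w_\pm$.

Let $\cZ(w)$ be the space of smooth forms $\eta=\eta_1\,dt/t+\eta_2\,d\bar t/\bar t$ on the universal cover of $\C^\ast$ such that $D\eta=0$ and $\eta(\phi+2\pi)=q\,\eta(\phi)$, and such that, for some $\eps>0$, the norms $|\eta_1|_G,|\eta_2|_G$ are $O(r^\eps)$ at $0$ and $O(e^{-\eps r})$ at $\infty$. We use the inner product
\[
(\eta,\eta')=\int_\R\int_{-\pi}^{\pi}\big(h(\eta_1,\eta_1')+h(\eta_2,\eta_2')\big)\,d\phi\,ds .
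\]

Along a ray we have $\nabla\Psi^w_\pm=-(tB+\bar tB^\ast)\Psi^w_\pm$. By Proposition \ref{ends}(b), each column $\psi$ therefore has $|\psi|_G=r^{o(1)}$ as $r\to0$. Also $|a^T\psi|\le|a|_G|\psi|_G$, because $G^T=G^{-1}$. Hence the closed forms
\[
\omega_\pm=\eta^T\Psi_\pm^w
\]
have coefficients $O(r^{\eps/2})$ with respect to $ds,d\phi$ at $0$. At $\infty$ they are controlled by (\ref{small}). So Lemma \ref{per} applies, and defines the \emph{period map}
\[
P:\cZ(w)\to\V_w .
\]

\subsection{Forms of fixed angular momentum}\label{4.2} \

Let $p\in\Z$ and $\al=\ka-p$. Let $K_p(w)\subset\cZ(w)$ be the subspace of forms
\[
\eta=a(s)\,e^{i\al\phi}\,\frac{dt}{t}+b(s)\,e^{i(\al-1)\phi}\,\frac{d\bar t}{\bar t}.
\]
For such a form, $D\eta=0$ is equivalent to
\begin{equation}\label{dirac}
\nabla a=(\al+Q)a-2rBb,\qquad \nabla b=(1-\al-Q)b-2rB^\ast a .
\end{equation}

\begin{lemma}\label{dim}
The spaces $K_p(w)$ form a real-analytic vector bundle of rank $h^p$ on $X$. The inner product and the map $P$ are real-analytic on it.
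\end{lemma}

\begin{proof}
As $s\to-\infty$, the coefficient matrix of (\ref{dirac}) in a parallel unitary frame converges. The limit has eigenvalues $\al+\mu_j$ and $1-\al-\mu_j$. By Lemma \ref{eig} none is zero, and exactly $n+h^p$ are positive. As $r\to\infty$, the coefficient matrix with respect to $d/dr$ in the standard frame converges, and the limit has eigenvalues $\pm2|B_j|$. So there is an exponential dichotomy at each end \cite{Co78}. The solutions which decay at $0$ and at $\infty$ form spaces of dimensions $n+h^p$ and $n$. Their intersection is $K_p(w)$.

We claim that these spaces are transversal. Their common annihilator consists of the solutions of the adjoint system
\[
\nabla a=-(\al+Q)a+2rBb,\qquad \nabla b=-(1-\al-Q)b+2rB^\ast a
\]
which decay at both ends. Using $\nabla(rB)=rB+[Q,rB]$ we find, for such a solution,
\[
\pa_s\,h(rBb,a)=2|rB^\ast a|_G^2+2|rBb|_G^2 .
\]
The integral of the left side is zero and $B$ is invertible, so $a=b=0$. This proves the claim, and so $\dim K_p(w)=h^p$.

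The system is affine in $w$ and $\bar w$. If these are treated as independent variables, the dichotomies persist in a complex neighbourhood. The decaying solutions are holomorphic there, with uniform rates of decay. This gives the analyticity. It also shows that derivatives in $w,\bar w$ decay in the same way.
\end{proof}

\subsection{The bilinear relation}\label{4.3} \

\begin{proposition}\label{bil}
Let $\re w<\re u_1$. For $\eta\in\cZ(w)$ and $\eta'\in K_p(w)$,
\begin{equation}\label{riemann}
\sin(\pi\ka)\,\lan P\eta,P\eta'\ran=(-1)^p\,(\eta,\eta').
\end{equation}
\end{proposition}

\begin{proof}
Let $\iota$ be the map $\phi\mapsto\phi-\pi$. The $2$-form $h(\eta\wedge\iota^\ast\eta')$ is single-valued on $\C^\ast$, and we compute its integral $\mathcal I$ in two ways. First, $\iota^\ast\eta_1'=e^{-i\pi\al}\eta_1'$ and $\iota^\ast\eta_2'=-e^{-i\pi\al}\eta_2'$, while $dt\wedge d\bar t/r^2=-2i\,ds\wedge d\phi$. Therefore
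\begin{equation}\label{first}
\mathcal I=-2i\,e^{i\pi\ka}(-1)^p\,(\eta,\eta').
\end{equation}

For the second computation, let $\Psi$ be the continuation of $\Psi_+^w$ to $|\phi|\le\pi$. In the lower half-plane it equals $\Psi^w_-S^{-T}$. As all $\re B_j>0$, the coordinate vector of $P\eta$ on $X_+$ is $z=\int_0^{+\infty}\Psi^T\eta$. Define $z'$ similarly. Then
\[
\xi(t)=-\Psi(t)^{-T}\int_t^{+\infty}\Psi^T\eta
=-\Psi(t)^{-T}z+\Psi(t)^{-T}\int_0^t\Psi^T\eta
\]
satisfies $D\xi=\eta$.

At $0$ we have $|\xi|_G=O(r^{-\eps})$ for every $\eps>0$. At $\infty$, $\xi$ is bounded. To see this, note that the first formula for $\xi$ does not depend on the choice of fundamental solution. Use $\Psi^w_\pm$ in the half-plane containing $t$, and integrate over the horizontal line $t'\in t+\R_{\ge0}$. The exponential factors are then $e^{-2(t'-t)\re B_j}\le1$. The integrals of $\|Y_\pm^T\eta\|$ over horizontal lines are uniformly bounded, and $Y_\pm^{-1}$ is bounded for large $r$.

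The connection $d+Q\,dt/t$ preserves $h$. The form $B\,dt+B^\ast d\bar t$ is self-adjoint and changes sign under $\iota$. Hence $d\,h(\xi,\iota^\ast\eta')=h(\eta\wedge\iota^\ast\eta')$. Apply Stokes' theorem on $|\phi|\le\pi$. By the bounds on $\xi$, only the two edges contribute, and
\[
\mathcal I=\int_0^{\infty}h\big(q\,\xi|_{\phi=-\pi}-\xi|_{\phi=\pi}\,,\ \eta'|_{\phi=0}\big).
\]
The term $\Psi^{-T}\int_0^t\Psi^T\eta$ is multiplied by $q$ when $\phi$ increases by $2\pi$, so it drops out. By (\ref{anti}) and (\ref{stokes}),
\[
\Psi^{-T}|_{\phi=\pi}=\Psi(r)S^T,\qquad \Psi^{-T}|_{\phi=-\pi}=\Psi(r)S .
\]
Thus $q\,\xi|_{-\pi}-\xi|_{\pi}=-(q-1)\Psi(r)Hz$. Finally $G\Psi=\bar\Psi$ gives $\int_0^\infty h(\Psi v,\eta')=z'^\dagger v$ for any $v\in\C^n$. So
\[
\mathcal I=-(q-1)\,z'^\dagger Hz=-2i\,e^{i\pi\ka}\sin(\pi\ka)\,\lan P\eta,P\eta'\ran .
\]
Comparison with (\ref{first}) completes the proof.
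\end{proof}

\begin{corollary}\label{vhs}
The bundles $\cH^p=P(K_p)$ have rank $h^p$ and form a polarized variation of Hodge structure on $\V$. For $\eta\in K_p(w)$ we have $\sin(\pi\ka)|P\eta|^2=(\eta,\eta)$.
\end{corollary}

\begin{proof}
By Lemma \ref{dim} and analytic continuation, (\ref{riemann}) holds at every $w\in X$ for $\eta\in\bigoplus_{p'}K_{p'}(w)$. The $K_p$ are mutually orthogonal. So $P$ is injective on their sum, and the $\cH^p$ are orthogonal and definite of sign $(-1)^p$. They span $\V$ because $\sum h^p=n$.

Let $\eta$ be a local analytic section of $K_p$. Differentiating $\eta^T\Psi^w_\pm$ shows that $\pa_w\eta+t\eta\in\cZ(w)$ and
\[
\pa_w(P\eta)=P(\pa_w\eta+t\eta).
\]
The two terms depend on $\phi$ as elements of $K_p$ and $K_{p-1}$ do. By (\ref{riemann}), $\pa_w(P\eta)$ is orthogonal to $\cH^{p'}$ for $p'\ne p,p-1$. This proves the first inclusion in (\ref{trans}) for $\re w<\re u_1$, and hence on $X$ by analyticity. The second follows in the same way from $\pa_{\bar w}\eta+\bar t\eta$.
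\end{proof}

\subsection{The vanishing cycles}\label{4.4} \

\begin{proposition}\label{lef}
This variation is of Lefschetz type.
\end{proposition}

\begin{proof}
Fix $k$ and $p\ne0$. Let $w=u_k+i\eps$, and let $\eta\in K_p(w)$ have norm $1$. By Corollary \ref{vhs} it suffices to show that $\lan P\eta,\de_k\ran\to0$ along any sequence of such $\eps,\eta$ with $\eps\downarrow0$.

Fix a small $\vartheta>0$. Let $\psi$ be the $k$-th column of $\Psi^w_-$, continued to $-\pi-\vartheta\le\phi\le\vartheta$. By (\ref{stokes}) and (\ref{small}),
\[
\psi=\big(e_k+O(e^{-cr})\big)e^{-2\eps\im t}
\]
on this sector. The periods $z_j^+$ can be computed on the ray $\phi=\vartheta$ for $j\ge k$, and on the ray $\phi=\pi-\vartheta$ for $j\le k$. Therefore
\[
(1-\bar q)\lan P\eta,\de_k\ran=(Sz^+-\bar qS^Tz^+)_k
=\Big(\int_{\phi=\vartheta}-\int_{\phi=-\pi-\vartheta}\Big)\eta^T\psi .
\]
The form is closed, so the parts of the two rays in $r<R/\eps$ may be replaced by an arc of the circle $r=R/\eps$. Average over $R\in[1,2]$ and put $\sigma=\log(\eps r)$. The right side becomes
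\[
\int_0^\infty(a_kg_1+b_kg_2)\,d\sigma+o(1),
\]
where $a_k,b_k$ are the $k$-th entries of $a,b$, and $g_1,g_2\in L^2(d\sigma)$ do not depend on $\eps$.

It remains to show that $a_k,b_k$ tend weakly to zero. On any half-line $\sigma\ge\sigma_0$, the matrices $G-I$, $Q$ and $r(U^\ast-\bar U)$ tend uniformly to zero. So, by (\ref{dirac}), any weak limit $(a_0,b_0)$ of $(a_k,b_k)$ is a solution in $L^2(\R)$ of the scalar system
\[
a_0'=\al a_0+2ie^\sigma b_0,\qquad b_0'=(1-\al)b_0-2ie^\sigma a_0 .
\]
This gives $(|a_0|^2-|b_0|^2)'=2\al|a_0|^2+2(\al-1)|b_0|^2$. Since $p\ne0$, the numbers $\al$ and $\al-1$ have the same sign. Thus $|a_0|^2-|b_0|^2$ is monotone and integrable, hence zero, and then $a_0=b_0=0$.
\end{proof}

This proves the implication ``only if'' in Theorem \ref{B}.

\section{The vanishing lemma}\label{5}

In this section we assume that $\V$ carries a variation of Lefschetz type, and prove that $S\in\cS(u)$.

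\subsection{Preparation}\label{5.1} \

According to (\ref{trans}), write $\pa_w=\nabla'+\theta$ and $\pa_{\bar w}=\nabla''+\theta^\ast$, where $\nabla',\nabla''$ preserve each $\cH^p$. Then $\nabla',\nabla''$ form a unitary connection for the Hodge norm, $\theta$ is nilpotent, and $\theta^\ast$ is its adjoint. Flatness gives $[\nabla'',\theta]=[\nabla',\theta^\ast]=0$.

We need two results of Griffiths and Schmid (\cite{Sc73}, section 3 and Corollary 4.11), applied to the real variation $\V\oplus\bar\V$:

(i) The form $\theta\,dw$ is bounded with respect to the Poincar\'e metric of $X$. In particular $|\theta|=O(1/|w|)$ at $\infty$, so the norms $|\de_j|$ grow at most polynomially.

(ii) A polarized variation on a punctured disk with trivial monodromy extends to a polarized variation on the disk.

\begin{lemma}\label{local}
Near $u_k$, on $X_+$, all $|\de_j|$ are bounded. Moreover, for $p\ge1$,
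\[
|\pi^p\de_k|=O(|B_k|^{p-\ka}),\qquad |\pi^{-p}\de_k|=O(|B_k|^{p-1+\ka}).
\]
\end{lemma}

\begin{proof}
Put $\zeta=w-u_k$. As $\ka$ is rational, $T_k$ has finite order $\ell$. By (ii) the variation extends to the disk with coordinate $\zeta^{1/\ell}$. So the Hodge norm is comparable with a constant norm in the flat frame.

The bundle $F^p=\bigoplus_{p'\ge p}\cH^{p'}$ is holomorphic. For $p\ge1$ its central fibre lies in $\de_k^\perp$, by the Lefschetz condition, and $T_k$ is the identity on $\de_k^\perp$. Averaging over the covering group therefore gives a holomorphic frame of $F^p$ near the centre whose members $v$ are single-valued sections of $\V$. Write $v=v^\perp+\lan v,\de_k\ran\de_k$. Then $v^\perp$ is holomorphic in $\zeta$. The function $\lan v,\de_k\ran$ is bounded and has monodromy $\bar q$, so it is $\zeta^{1-\ka}$ times a holomorphic function.

This is the case $p=1$ of the estimate
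\[
|\lan v,\de_k\ran|\le C|\zeta|^{p-\ka}\,|v^\perp|\qquad(v\in F^p).
\]
If $p\ge2$ and $v$ is a member of the frame, then $\pa_wv\in F^{p-1}$. By induction $\pa_w\lan v,\de_k\ran=O(|\zeta|^{p-1-\ka})$, and integration gives the estimate for $p$. The bound for $\pi^p\de_k$ follows.

For $\pi^{-p}\de_k$ use the antiholomorphic bundle $\bigoplus_{p'\le-p}\cH^{p'}$. The only change is that $\lan v,\de_k\ran$ is now $\bar\zeta^{\ka}$ times an antiholomorphic function.
\end{proof}

\subsection{The homogeneous problem}\label{5.2} \

\begin{proposition}\label{van}
For every $r>0$, any solution $\rho_\pm$ of (\ref{hom}) is zero.
\end{proposition}

\begin{proof}
After rescaling $u$ and $w$ we may take $r=1$. For $l\in\Z$ apply Lemma \ref{per} to
\[
\omega_\pm=x^{\ka+l}\,\rho_\pm(x)\,\cE(x)\,e^{wx+\bar w/x}\,\frac{dx}x .
\]
We obtain smooth sections $Z_l$ of $\V$ on $X$, with $\pa_wZ_l=Z_{l+1}$ and $\pa_{\bar w}Z_l=Z_{l-1}$. Put
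\[
f_l=\sum_p\pi^pZ_{l-p}.
\]
Taking Hodge components of these two equations, we find
\begin{equation}\label{chain}
\nabla'f_l=(1-\theta)f_{l+1},\qquad \nabla''f_l=(1-\theta^\ast)f_{l-1}.
\end{equation}
Hence $\nabla''\nabla'f_0=(1-\theta)(1-\theta^\ast)f_0$ and $\nabla'\nabla''f_0=(1-\theta^\ast)(1-\theta)f_0$. It follows that
\[
\pa_w\pa_{\bar w}|f_0|^2=|\nabla'f_0|^2+|\nabla''f_0|^2+|(1-\theta^\ast)f_0|^2+|(1-\theta)f_0|^2\ge0 .
\]

Next we estimate $Z_l=\sum_jz_{l,j}\de_j$ on $X_+$. Through the jump relation, $\rho_+$ extends to a sector slightly larger than the upper half-plane, with the same bound. So the ray of integration can always be chosen with $\re(B_jx)\ge c|B_jx|$, and
\[
|z_{l,j}|\le C\int_0^\infty\frac{x^{\ka+l}}{1+x}\,e^{-c|B_j|(x+1/x)}\,\frac{dx}x .
\]
This decays exponentially as $w\to\infty$, so $|f_0|\to0$ there by (i). As $w\to u_k$, the $z_{l,j}$ with $j\ne k$ are bounded, and so is $z_{0,k}$. For $p\ge1$,
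\[
z_{-p,k}=O(|B_k|^{\ka-p}),\qquad z_{p,k}=O(|B_k|^{1-\ka-p}).
\]
These powers are exactly compensated by Lemma \ref{local}, so $|f_0|$ is bounded near $u_k$.

Thus $|f_0|^2$ extends to a subharmonic function on $\C$ which tends to zero at $\infty$, and so $f_0=0$. The operators $1-\theta$ and $1-\theta^\ast$ are invertible, so (\ref{chain}) gives $f_l=0$ for all $l$. Hence all $Z_l$ vanish. On a fixed ray, each entry of $\omega_\pm$ is then an exponentially decaying density with all moments zero. So $\rho_\pm=0$.
\end{proof}

\section{Global solutions}\label{6}

We can now prove the theorems stated in section \ref{1}.

\subsection{The classification}\label{6.1} \

\begin{proof}[Proof of Theorem \ref{A}]
In section \ref{7} we show that $\cA(u)$ is compact and star-shaped, and that $m\mapsto G$ is a continuous bijection onto the global solutions. The Stokes matrix depends continuously on the coefficients of (\ref{lin}), and it determines $G$ by Proposition \ref{RH}. So $m\mapsto S$ is a continuous bijection from a compact space onto $\cS(u)$.
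\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The equivalence and (\ref{hp}) follow from Corollary \ref{vhs} and Propositions \ref{lef}, \ref{van}, \ref{RH}, once uniqueness is known. A subspace invariant under $T_k$ either contains $\de_k$ or is orthogonal to it. As $H$ is invertible, $\V$ is therefore a sum of irreducible local systems, one for each connected component of the graph of $S$. They are pairwise non-isomorphic, being singular at different points. By \cite{De87}, Proposition 1.13, a polarized variation on such a sum is unique up to a shift of the grading on each summand. The Lefschetz condition fixes the shifts.
\end{proof}

\begin{remark}
In the Toda case a unitary change of basis makes $U$ the cyclic shift $e_j\mapsto e_{j-1}$, and makes $G$ and $m=\diag(m_j)$ diagonal. The condition $m\in\cA(u)$ becomes $m_{j-1}-m_j\ge-1$. These are the inequalities defining the polytope of \cite{GIL}.
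\qed
\end{remark}

\subsection{The threshold $\hat c=1$}\label{6.2} \

Since $m$ is skew-symmetric and purely imaginary, $\bar E_\mu=E_{-\mu}$, and $E_\mu^TE_{\mu'}=0$ unless $\mu+\mu'=0$. We shall use the following consequence.
\begin{equation}\label{top}
\begin{gathered}
\text{If $\hat c>1$, and $AE_\mu\subseteq\textstyle\bigoplus_{\mu'\ge\mu-1}E_{\mu'}$ for all $\mu$,}\\
\text{then $v^TAv=0$ for all $v\in E_{\hat c/2}$.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
(a) Take $\ka=\frac12$. If $\hat c<1$, then $H$ is invertible by Lemma \ref{eig} and $h^0=n$. So $S+S^T=2H>0$.

Conversely, let $H>0$. Then $\cH^0=\V$ is a variation of Lefschetz type. By Theorem \ref{B}, $S\in\cS(u)$ and $h^0=n$, so $\hat c<1$.

Every $m\in\fp$ with $\hat c\le1$ lies in $\cA(u)$. So the homeomorphism of Theorem \ref{A} takes the open ball $\hat c<1$ onto the convex set $S+S^T>0$. It takes the closure of the first onto the closure of the second.

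(b) Both $m$ and $S$ range over spaces of dimension $n(n-1)/2$. By invariance of domain, it suffices to show that no interior point $m$ of $\cA(u)$ has $\hat c\ge1$. After scaling such a point slightly we have $\hat c>1$. Let $0\ne v\in E_{\hat c/2}$. By (\ref{top}), $(gv)^TU(gv)=0$ for $g\in\mathrm{SO}_n$ near $I$, and hence for all $g\in\mathrm{SO}_n$. As $v^Tv=0$, we can make $gv$ a multiple of $e_1\pm ie_2$. This gives $u_1=u_2$, a contradiction.

(c) Let $\Omega$ be the open set. By Proposition \ref{RH}, $\mathrm{RH}(u,S,1)$ is solvable on the cone $\R_{>0}\Omega$, and defines there a function $G(u)=Y(0)^{-1}\in\cM$. Restrict it to a complex line $U+\tau A$, with $A$ diagonal. Liouville's theorem gives
\[
\pa_\tau\Psi=-(xA+G^{-1}G_\tau)\Psi,\qquad \pa_{\bar\tau}\Psi=-x^{-1}A^\ast\Psi ,
\]
and so $(G^{-1}G_\tau)_{\bar\tau}=[A,A^\ast]$.

Fix $u\in\Omega$ and a small $\eps>0$. Apply Lemma \ref{apriori} to the disk $rU+\tau r\eps\,e_ke_k^T$, $|\tau|<1$. It shows that $r|e_ke_k^T|_{G(ru)}$ is bounded as $r\to0$. By (\ref{asym}), $\|r^me_ke_k^Tr^{-m}\|\le r^{-1+o(1)}$. Thus $A=e_ke_k^T$ satisfies the hypothesis of (\ref{top}). If $\hat c>1$, every coordinate of every $v\in E_{\hat c/2}$ would be zero. So $\hat c\le1$, and (a) applies.
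\end{proof}

\subsection{The case $n=3$}\label{6.3} \

\begin{proof}[Proof of Theorem \ref{D}]
Let $m$ have eigenvalues $\mu,0,-\mu$, with $\mu=\hat c/2>\frac12$. It is determined by $\mu$ and the line $E_\mu=\C v$, where $v^Tv=0$. If $m\in\cA(u)$ and $\mu>1$, then $v$ is an eigenvector of $U$, which contradicts $v^Tv=0$. For $\mu\le1$ the condition $m\in\cA(u)$ is $v^TUv=0$. So $(v_1^2,v_2^2,v_3^2)$ is proportional to $(u_2-u_3,u_3-u_1,u_1-u_2)$. This gives four solutions, conjugate under the matrices $\diag(\eps_1,\eps_2,\eps_3)$. Their Stokes matrices are conjugate in the same way.

Take one of them, and let $\ka=\frac12$. Then $\V$ is real, $h^{-1}=h^0=h^1=1$, and $H=\frac12(S+S^T)$ has signature $(1,2)$. The map $\eta\mapsto G^{-1}\bar\eta$ conjugates the forms $\eta^T\Psi_\pm^w$ and takes $K_p$ to $K_{-p}$. So $\overline{\cH^p}=\cH^{-p}$.

Hence $\cH^0$ is a real positive line, that is, a point $f(w)$ of the hyperbolic plane. Equivalently, $f$ is given by the non-real isotropic line $\cH^1$, so it is holomorphic for a suitable orientation. The reflection $T_k$ acts as the half-turn about the point $\R\de_k$, and $f(w)\to\R\de_k$ as $w\to u_k$. In particular $f$ is not constant. In the disk model centred at $\R\de_k$, it is an odd function of $(w-u_k)^{1/2}$.

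Let $e^{2\varphi}|dw|^2$ be the pull-back of the hyperbolic metric. The function
\[
\varphi+\tfrac12\textstyle\sum_k\log|w-u_k|
\]
is subharmonic on $\C$. By the Schwarz lemma it is at most $\frac12\log|w|+O(1)$ at $\infty$. So its total Riesz mass is $\frac12-\beta$, with $0\le\beta<\frac12$. A critical point of $f$, or a zero of order greater than $1$ in $(w-u_k)^{1/2}$, would contribute mass at least $1$. Thus the metric is smooth on $X$ and has cone angle $\pi$ at each $u_k$. Its isolated singularity at $\infty$ is a cone point or a cusp \cite{He62}, and the angle is $2\pi\beta$.

The monodromy around a large circle is $A_3^{-1}A_0=-S^{-T}S$. By Lemma \ref{eig}, $\beta\equiv\pm\mu$ modulo $\Z$, so $\beta=1-\mu$. The metric is therefore the one in the statement, and $p_k=\R\de_k$. Since the $\de_k$ are unit vectors, $S_{jk}=2\lan\de_j,\de_k\ran=2\eps_j\eps_k\cosh\dist(p_j,p_k)$, where $\eps_k$ records the sheet of the hyperboloid containing $\de_k$.
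\end{proof}

\begin{corollary}\label{markov}
Let $n=3$. If a global solution has integer Stokes matrix and $\hat c>1$, then $\hat c=2$ and $u_1,u_2,u_3$ form an equilateral triangle.
\end{corollary}

\begin{proof}
After changing signs, the entries $a,b,c$ of $S$ above the diagonal are integers $\ge3$. By Lemma \ref{eig}, $\det(S+S^T)=8\cos^2\pi\mu$, that is,
\[
a^2+b^2+c^2-abc=4\sin^2\pi\mu\in[0,4).
\]
We use Markov's descent, as in \cite{CV93}. Let $a\le b\le c$. If $c>ab/2$, replace $c$ by $ab-c$. This preserves the left side, and the new entry is $\ge3$, since otherwise the left side would be $\ge4$. Eventually $c\le ab/2$, and then the left side is at most $a^2+(2-a)b^2\le0$. So $\mu=1$, and we have reached $(3,3,3)$.

The double cover of $X$ branched at the $u_k$ is thus a complete hyperbolic once-punctured torus. Its group is generated by two products of half-turns, and these and their product have traces $a,b,c$. The descent is a change of generators. The group with traces $(3,3,3)$ is the commutator subgroup of the modular group, whose quotient is the equianharmonic torus \cite{Co55}. So the triangle is equilateral.
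\end{proof}

\section{Appendix: p.d.e.\ theory}\label{7}

In this appendix we establish the bijection $G\leftrightarrow m$ and prove Proposition \ref{ends}. We regard $G$ as a function of $s$.

\subsection{Convexity and an a priori estimate}\label{7.1} \

With the metric $|\dot G|^2=\tr(G^{-1}\dot G)^2$, the space $\cM$ is complete, simply connected and non-positively curved. The geodesics through $I$ are the curves $e^{2sm}$, of speed $2|m|$, where $|m|^2=\tr m^2$. Condition (\ref{asym}) means $\dist(G(s),e^{2sm})=o(|s|)$ as $s\to-\infty$.

Let $N(G)=|U|_G^2=\tr UU^\ast$. Identifying $\dot G$ with $G^{-1}\dot G$, we have $\grad N=[U,U^\ast]$, so $|\grad N|\le2N$. Equation (\ref{tt}) becomes
\begin{equation}\label{newton}
\nabla_s\dot G=4e^{2s}\grad N .
\end{equation}
Along a geodesic, $N$ is a sum of exponentials with positive coefficients. So $N$ and $\log N$ are convex. By Schur's inequality $N\ge N(I)$, with equality only if $U$ is normal for $G$. In that case $G$ is diagonal, so $G=I$. The Hessian at $I$ is $\sum|u_j-u_k|^2|\dot G_{jk}|^2$, which is positive definite on $\fp$. In particular $N$ is proper.

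From the definition of $\cA(u)$,
\begin{equation}\label{Au}
\cA(u)=\{m\in\fp\mid N(e^{2sm})\le N(I)\,e^{-2s}\ \text{for all }s\le0\},
\end{equation}
and the set is unchanged if $N(I)$ is replaced by a larger constant. So $\cA(u)$ is compact and star-shaped.

Suppose that two curves satisfy (\ref{newton}) up to errors $\eps_1,\eps_2$. As the distance is convex on $\cM\times\cM$ and $N$ is convex,
\begin{equation}\label{convex}
\dist(G_1,G_2)''\ge-|\eps_1|-|\eps_2|
\end{equation}
in the sense of distributions. The same holds with the geodesic equation in place of (\ref{newton}). For a solution $G$, the function $d(s)=\dist(G(s),I)$ is convex, and the comparison with Euclidean space gives
\begin{equation}\label{radial}
(d^2)''\ge2|\dot G|^2,\qquad d\cdot d''\ge4e^{2s}\big(N(G)-N(I)\big).
\end{equation}

The next lemma is a form of the main estimate of Simpson \cite{Si90}.

\begin{lemma}\label{apriori}
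Let $A$ be a constant matrix with eigenvalues of modulus at most $R$. If $G>0$ solves $(G^{-1}G_\tau)_{\bar\tau}=[A,A^\ast]$ on $|\tau|<1$, then $|A|_{G(0)}\le C(1+R)$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
The equation gives $\pa_\tau\pa_{\bar\tau}\log|A|_G^2\ge|[A,A^\ast]|_G^2/|A|_G^2$. A normal nilpotent matrix is zero. So by compactness the right side is at least $c|A|_G^2$ wherever $|A|_G\ge C_0R$. At a maximum of $(\frac14-|\tau|^2)^2|A|_G^2$ on $|\tau|\le\frac12$, either $|A|_G\le C_0R$ or $c|A|_G^2\le\frac12(\frac14-|\tau|^2)^{-2}$. In both cases the bound follows.
\end{proof}

For any solution of (\ref{tt}) defined on $[r/2,3r/2]$ we obtain
\begin{equation}\label{bound}
N(G)\le C(1+r^{-2})\quad\text{at }r .
\end{equation}
By (\ref{newton}) and (\ref{radial}) the derivatives of $G$ are then locally bounded too. So every sequence of solutions, on intervals exhausting $\R$, has a subsequence which converges locally smoothly to a global solution.

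\begin{proof}[Proof of Proposition \ref{ends}(a)]
By (\ref{bound}), $d$ is bounded for $s\ge0$. So (\ref{radial}) gives $d''\ge c\,e^{2s}d$ there. Hence $d\to0$, and comparison with $e^{-c'r}$ gives $d=O(e^{-c'r})$. Then $Q_s=2r^2[U,U^\ast]$ is exponentially small. The limit of $Q$ is zero because $G$ converges.
\end{proof}

\subsection{Existence and uniqueness}\label{7.2} \

Let $G_1,G_2$ be global solutions. Their distance is convex, tends to $0$ at $+\infty$, and is at most a constant $C=C(u)$ at $s=0$. Let $\ell$ be the limit of $\dist(G_1,G_2)/|s|$ at $-\infty$. Then
\begin{equation}\label{slope}
\dist(G_1,G_2)\le C+\ell|s|\quad(s\le0),\qquad\text{and $G_1=G_2$ if $\ell=0$}.
\end{equation}
So $m$ determines $G$. Also $G$ determines $m$, because distinct geodesics from $I$ diverge at least linearly.

\begin{proposition}\label{exist}
For each $m\in\cA(u)$ there is a global solution $G_m$ satisfying (\ref{asym}), and it depends continuously on $m$.
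\end{proposition}

\begin{proof}
Let $0<\la<1$. Minimize $\int(\frac12|\dot G|^2+4e^{2s}N)\,ds$ on $[-L,L]$, subject to $G(-L)=e^{-2\la Lm}$ and $G(L)=I$. The minimizer solves (\ref{newton}). By (\ref{Au}), the geodesic $e^{2\la sm}$ solves (\ref{newton}) on $s\le0$ up to an error of at most $8N(I)e^{2(1-\la)s}$. The distance between the two curves vanishes at $-L$, and is bounded at $0$ by (\ref{bound}). By (\ref{convex}) it is bounded on $[-L,0]$ by a constant $C_\la$ which does not depend on $L$ or $m$. Letting $L\to\infty$ we obtain a global solution $G^\la$ with
\[
\dist(G^\la(s),e^{2\la sm})\le C_\la\qquad(s\le0).
\]

By (\ref{slope}), $\dist(G^\la,G^{\la'})\le C+2|\la-\la'|\,|m|\,|s|$. Let $G_m$ be a limit of a sequence $G^{\la'}$ with $\la'\to1$. Then, for every $\la<1$,
\begin{equation}\label{unif}
\dist(G_m(s),e^{2sm})\le C+C_\la+4(1-\la)|m|\,|s|\qquad(s\le0).
\end{equation}
This implies (\ref{asym}). The constants do not depend on $m$. So if $m_j\to m$, every limit of a subsequence of $G_{m_j}$ satisfies (\ref{unif}), and equals $G_m$ by uniqueness.
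\end{proof}

\subsection{Solutions without boundary conditions}\label{7.3} \

\begin{proposition}\label{all}
Every global solution satisfies (\ref{asym}) for some $m\in\cA(u)$, and Proposition \ref{ends}(b) holds.
\end{proposition}

\begin{proof}
{\em Step 1: the choice of $m$.} For $L\ge1$ define $m_L\in\fp$ by $G(-L)=e^{-2Lm_L}$. By (\ref{bound}) and the convexity of $\log N$, we have $N(e^{2sm_L})\le Ce^{-2s}$ on $[-L,0]$. Taking $s=-1$ shows that $m_L$ is bounded, so $d=O(|s|)$. Let $m$ be the limit of $m_L$ along some sequence $L\to\infty$. Then $m\in\cA(u)$ by (\ref{Au}).

{\em Step 2: the acceleration is integrable.} The function $\frac12|\dot G|^2-4e^{2s}N$ has derivative $-8e^{2s}N$, and $e^{2s}N$ is bounded for $s\le0$. If $\int_{-\infty}^0e^{2s}N\,ds$ were infinite, then $|\dot G|\to\infty$ as $s\to-\infty$. By (\ref{radial}) this contradicts $d=O(|s|)$. So $e^{2s}N$ and $\eps(s)=|\nabla_s\dot G|$ are integrable at $-\infty$. It follows that $Q$ converges in a parallel frame. Then $e^{2s}N$ has bounded logarithmic derivative, and so it tends to zero. Thus $r|U|_G\to0$.

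{\em Step 3: the asymptotics.} Compare $G$ with the geodesic $e^{2sm_L}$ on $[-L,0]$. The distance vanishes at $-L$ and has second derivative $\ge-\eps$. The Green's function of the interval is at most $\min(|s|,|s'|)$. Letting $L\to\infty$ along our sequence, we find
\[
\dist(G(s),e^{2sm})\le d(0)+\int_{-\infty}^0\min(|s|,|s'|)\,\eps(s')\,ds'=o(|s|).
\]
This is (\ref{asym}).

{\em Step 4: the limit of $Q$.} We now have $d/|s|\to2|m|$, so $|d'|\to2|m|$ by convexity. By (\ref{radial}), $\lim|\dot G|\le2|m|$. Since $|d'|\le|\dot G|$, the component of $\dot G$ orthogonal to the geodesic from $I$ tends to zero. Hence $|Q(-L)-m_L|_{G(-L)}\to0$, and the eigenvalues of $Q$ converge to those of $m$.
\end{proof}

\end{document}
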